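# Translating solitons of finite entropy: a slab theorem and Chini's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a complete connected embedded translator in $\mathbb R^3$ with entropy less than $3$ is convex if it has finite genus *or* lies in a slab. Previously both hypotheses were needed. In particular, Chini's conjecture holds. For arbitrary finite entropy and finite genus, we prove that a translator either lies in a slab or has only paraboloidal ends.

## 1. Introduction

A *translator* is a smooth surface $\Sigma\subset\mathbb R^3$ with $\vec H=e_3^\perp$, so that $\Sigma+te_3$ is a mean curvature flow. Its entropy is
$$\lambda(\Sigma)=\sup_{p,\,r>0}\Theta(p,r),\qquad \Theta(p,r)=\frac1{4\pi r^2}\int_\Sigma e^{-|X-p|^2/4r^2}.$$
By Spruck–Xiao [SX] and Hoffman–Ilmanen–Martín–White [HIMW], a complete connected mean convex translator is convex. It is a vertical plane, a possibly tilted grim reaper cylinder, a $\Delta$-wing, or the bowl.

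### Previous results

The following are known for complete connected embedded translators.

* Hershkovits [He] proved that $\lambda\le\sqrt{2\pi/e}$ holds only for planes and the bowl.
* Chini [Ch] proved convexity when $\lambda<3$, $\Sigma$ is simply connected, and $\Sigma$ lies in a slab. He conjectured that the slab hypothesis can be removed, and asked whether the topological hypothesis is needed.
* Gama, Martín and Møller [GMM1, GMM2] developed a structure theory for translators of finite genus and finite entropy in slabs. They recently proved convexity when $\lambda<3$, the genus is finite, **and** $\Sigma$ lies in a slab [GMM3, Theorem III]. To my knowledge this is the strongest previous form of Chini's theorem.

### New results

**Theorem A.** *Let $\Sigma\subset\mathbb R^3$ be a complete connected embedded translator with $\lambda(\Sigma)<3$. Suppose that $\Sigma$ has finite genus **or** lies in a slab. Then $\Sigma$ is a vertical plane, a possibly tilted grim reaper cylinder, a $\Delta$-wing, or the bowl.*

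This proves Chini's conjecture and answers his question. The constant $3$ is sharp, because of the pitchforks of [HMW]. The theorem makes no claim about translators of infinite genus that lie in no slab.

The slab hypothesis is removed by a result valid for every finite entropy.

**Theorem B.** *Let $\Sigma\subset\mathbb R^3$ be a complete connected embedded translator of finite genus and finite entropy. Then one of the following holds for some integer $m\ge1$.*

1. *$\Sigma$ lies in a vertical slab, and $\lambda(\Sigma)=m$.*
2. *$\Sigma$ has exactly $m$ ends, $\lambda(\Sigma)=m\sqrt{2\pi/e}$, and $(x^2+y^2)/z\to2$ at infinity on $\Sigma$.*

**Corollary C.** *Let $\Sigma$ be a complete connected embedded translator of finite entropy.*

1. *If $\Sigma$ has finite genus and one end, for instance if it is simply connected, then it is the bowl or lies in a slab.*
2. *If $\Sigma$ is simply connected, has entropy $3$ and contains a vertical line, then it is a pitchfork.*
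3. *If $\Sigma$ is a graph, in any direction, over a domain contained in no strip, then it is a plane or the bowl.*

Part 2 removes the slab hypothesis from the main theorem of [GMM1]. Part 3 was conjectured in the introduction of [GMM1].

### Sources of the methods

The use of good time slices is due to Ilmanen [I2]. Cutting by vertical planes and applying the maximum principle follows [Ch, GMM1]. Quantization of the entropy is already known [SuW, GMM1]; the main new content of Theorem B is the confinement to a slab. Its analogue for ancient curve shortening flows is due to Choi–Seo–Su–Zhao [CSSZ], who also use a graphical region wider than the parabolic one.

Section 5 uses a weighted form of the vertical flux identity that appears in [GMM3], and earlier in work of Neves–Tian and Lynch–Tinaglia. It ends with the sliding method [BN], as used for reaction–diffusion fronts. Theorems A and B do not depend on the results of [GMM1, GMM2, GMM3].

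## 2. Notation and standard facts

Throughout, $\Sigma$ is a complete connected embedded translator with $\lambda=\lambda(\Sigma)<\infty$ and unit normal $\nu=(\nu_1,\nu_2,\nu_3)$. Write $X=(x,y,z)$, $X'=(x,y)$ and $\Pi(X)=(y,z)$. We identify the $(y,z)$-plane with $\{x=0\}$.

Let $L=\Delta+\nabla z\cdot\nabla$ on $\Sigma$. For a function $f$ on $\mathbb R^3$ we have $Lf=\operatorname{tr}_{T\Sigma}D^2f+f_z$. Hence
$$Lx=Ly=0,\quad Lz=1,\quad Ly^2\le2,\quad 2\le L|X'|^2\le4,\quad Le^{-z}\le0. \tag{2.1}$$

We use Allard's compactness and regularity theorems [A] and the following facts.

**(F1)** [Ch, Appendix; Hu] The surface $\Sigma$ is proper, and $\operatorname{area}(\Sigma\cap B_r(p))\le C\lambda r^2$. The quantity $\Theta(p+se_3,\sqrt{r^2+s})$ is nondecreasing in $s$ and tends to $\lambda$. Entropy is additive on unions of translators. It is at least $1$, with equality only for planes.

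**(F2)** [Br, I1, I2, W1] Given points $p_k$ and scales $r_k\to\infty$, put
$$M^k_t=r_k^{-1}(\Sigma-p_k+r_k^2te_3).$$
A subsequence converges to an integral Brakke flow $(\mu_t)_{t\in\mathbb R}$ of entropy at most $\lambda$, with these properties.

* The integrals $\iint H^2$ over $M^k_t$ are locally bounded, uniformly in $k$.
* Any limit of points $(X_k,t_k)$ with $X_k\in M^k_{t_k}$ has Gaussian density at least $1$ in the limit flow.
* Where smooth flows converge to a static plane of multiplicity one, the convergence is smooth.
* If the limit flow is supported in a plane, then $\mu_t$ is nonincreasing in $t$ and is an integer multiple of that plane for almost every $t$. This follows from Brakke's perpendicularity theorem and the constancy theorem.
* If $p_k=0$, the limit is called a *blow-down*. For $t<0$ it is self-similarly shrinking, with Gaussian area $\lambda$.

Since $M^k_{t+a/r_k}=M^k_t+ae_3$, the measure $\mu_t\,dt$ is invariant under vertical translations. Thus a blow-down has the form $\mu_t=(\sqrt{-t}\,\Gamma)\times\mathbb R$ for $t<0$.

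**(F3)** Ilmanen's local Gauss–Bonnet estimate [I2] bounds $\int_{B_r}|A|^2$ on a properly embedded surface in terms of $\int_{B_{2r}}H^2$, the genus, and the area ratios.

**(F4)** [AA] A stationary integral $1$-varifold in a Riemannian surface is a locally finite network of geodesic arcs with integer multiplicities.

**(F5)** [W2] Suppose smooth boundaries $\partial U_k$ converge to a varifold $V$, with area and $\int|H|$ locally bounded, and $U_k\to U$ in $L^1_{\rm loc}$. Then $V$ reduced mod $2$ is the boundary of $U$. In particular it is a cycle mod $2$.

**(F6)** [SoW] If the support of a stationary varifold lies on one side of a connected smooth minimal surface and touches it, then it contains that surface. Also, two connected properly embedded translators that touch, one lying locally on one side of the other, coincide. This follows from the strong maximum principle and analyticity.

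## 3. Finite genus: blow-downs and sheets

In Sections 3 and 4, $\Sigma$ has finite genus.

**Lemma 3.1 (good slices).** *Suppose $\mu_t=\Gamma_t\times\mathbb R$ for $t$ in an interval $I$. For almost every $t\in I$ there are a subsequence and regular values $\zeta_k\in(0,1)$ of $z$ on $M^k_t$ such that the curves $\gamma_k=M^k_t\cap\{z=\zeta_k\}$ satisfy:*

* *$\nu_3\to0$ locally uniformly on $\gamma_k$;*
* *$\gamma_k$ converges locally in $C^1$ to a locally finite family of complete immersed $C^1$ curves without transverse crossings, whose length measures add up to $\Gamma_t$.*

*Proof.* By Fatou's lemma, for almost every $t$ there is a subsequence along which $\int_{M_t^k}H^2$ is locally bounded. By (F3), so is $\int_{M_t^k}|A|^2$. On $M^k_t$ we have $|H|=r_k|\nu_3|$. The coarea formula and Sard's theorem give regular values $\zeta_k$ with
$$\int_{\gamma_k\cap B_j}\frac{1+|A|^2+r_k^2\nu_3^2}{|\nabla z|}\le C_j\qquad\text{for all }j,k. \tag{3.1}$$
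To treat all $j$ at once in these two selections, sum over $j$ with small positive weights. By (3.1), $\nu$ is locally uniformly $\frac12$-Hölder in arclength along $\gamma_k$.

Suppose $|\nu_3|\ge\varepsilon$ at a bounded sequence of points of $\gamma_k$. Since $\int_{\gamma_k}\nu_3^2\to0$ locally, the components through these points are closed curves of length tending to $0$, on which $|\nu_3|\ge\varepsilon/2$. Their curvature satisfies $|\kappa|\le|A|/|\nabla z|$. Integrating over them gives the contradiction
$$2\pi\le\int|\kappa|\le\frac2\varepsilon\int\frac{|A||\nu_3|}{|\nabla z|}\le\frac C{\varepsilon r_k}.$$

So $\nu_3\to0$, and (3.1) locally bounds the length and $\int\kappa^2$. This gives subsequential $C^1$ convergence. The limit has no transverse crossings because $\gamma_k$ is embedded.

To identify the limit, take $\phi=\phi(X')$ smooth with compact support, and put $F_k(\zeta)=\int_{M^k_t\cap\{z=\zeta\}}\phi|\nabla z|$. For regular values $\zeta,\tilde\zeta\in(0,1)$, the divergence theorem gives
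$$|F_k(\zeta)-F_k(\tilde\zeta)|\le\int_{M^k_t\cap\{0<z<1\}}(|\phi||H|+|D\phi|)\,|\nu_3|\to0.$$
Moreover
$$\int_0^1F_k=\int_{M^k_t\cap\{0<z<1\}}\phi\,(1-\nu_3^2)\to\int\phi\,d\Gamma_t.$$
Hence $\int_{\gamma_k}\phi\to\int\phi\,d\Gamma_t$. ∎

**Lemma 3.2** (compare [I2, SuW]). *There is an integer $m\ge1$ such that, for $t<0$, one of the following holds.*

* *(Planar case.) Every blow-down is a vertical plane through $0$ with multiplicity $m=\lambda$.*
* *(Cylindrical case.) Every blow-down is $\{|X'|^2=-2t\}$ with multiplicity $m$, and $\lambda=m\sqrt{2\pi/e}$.*

*Proof.* The cross-section $\Gamma$ is stationary for the length element $e^{-|X'|^2/4}ds$. By (F4) it is a geodesic network. By Lemma 3.1, all edges at a vertex have the same tangent line. Uniqueness of geodesics and stationarity then show that $\Gamma$ is a disjoint union of smooth properly embedded shrinking curves, each with constant multiplicity.

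These curves are lines through $0$ or the circle of radius $\sqrt2$ [AL]. Any two of them meet, so there is only one.

The time $-1$ slice of the rescaled flow depends continuously on the scale, so its set of limits is connected. The two cases therefore cannot both occur. ∎

**Lemma 3.3.** *$\Sigma$ has at most $m$ ends.*

*Proof.* Let $E$ be the closure of an unbounded component of the complement of a nonempty compact subsurface. For $p\in E$ put
$$f_p=|X'-p'|^2-5(z-z(p)).$$

We claim that $f_p>0$ on $\partial E$ for some $p\in E$. Otherwise $|X'|^2\le C-10z$ on $E$, so $z\to-\infty$ at infinity on $E$. For $\varepsilon>0$, the function $|X'|^2-z-\varepsilon e^{-z}$ then tends to $-\infty$ at infinity. It is a strict subsolution of $L$ by (2.1), so its maximum lies on $\partial E$. Letting $\varepsilon\to0$ gives $|X'|^2-z\le C$ on $E$, a contradiction.

Fix such a $p$, and let $T$ be large. Since $Lf_p<0$, the minimum of $f_p$ on $E\cap\{z\le T\}$, which is nonpositive, is attained on $\{z=T\}$. Hence $E$ meets $\{z=T,\ |X'|\le3\sqrt T\}$ for all large $T$.

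By Lemmas 3.1 and 3.2, for a sequence $T\to\infty$ the part of $\Sigma$ in this disc lies in $m$ connected curves of $\Sigma\cap\{z=T\}$. Distinct components $E$ must contain distinct curves. ∎

Thus $\Sigma$ is the union of a compact subsurface $\Sigma_0$ and finitely many annular ends. Let $\omega$ be a Jordan curve in the interior of one of these annuli $E$. Define $\Delta(\omega)$ to be the compact disc bounded by $\omega$ in $E$ if there is one. Otherwise let it be the compact annulus between $\omega$ and $\partial E$. Since $Lz=1$,
$$\text{if $\omega$ lies above $\Sigma_0$, then } z<\max_\omega z\ \text{ in the interior of }\Delta(\omega). \tag{3.2}$$

**Proposition 3.4 (sheeting).** *Suppose that for every $t$ in an open interval $I$, the measure $\mu_t$ is the plane $\{x=0\}$ with a fixed multiplicity $n\ge1$, and $z(p_k)-r_k^2t\to+\infty$. Then on compact subsets of $\mathbb R^3\times I$, for large $k$, the flow $M^k_t$ consists of $n$ disjoint graphs over $\{x=0\}$ that converge smoothly to $0$.*

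*Proof.* It suffices to prove this along a further subsequence of any subsequence. Translate so that $p_k=0$. Apply Lemma 3.1 at two times $t_2<t_1$ in $I$ that enclose a given compact subinterval. We obtain heights $z_i=-r_k^2t_i+O(r_k)$, with $\Sigma_0$ below $z_1$ and $z_1<z_2$.

Put $d=\sqrt{2(z_2-z_1)}$, which is comparable to $r_k$. Fix a large $\Lambda$ and let
$$\mathcal B=\{|x|\le r_k,\ |y|\le\Lambda d,\ z_1\le z\le z_2\}.$$
By (F2), $x=o(r_k)$ on $\Sigma\cap\mathcal B$. The top and bottom faces each meet $\Sigma$ in $n$ arcs. These arcs are graphs over the $y$-interval, and along them $(y,z)$ are local coordinates on $\Sigma$.

Let $\omega\subset\Sigma\cap\mathcal B$ be a Jordan curve. We first record two properties.

**(P)** *If $p\in\Delta(\omega)$ and $z(p)>z_1$, then some $X\in\omega$ has $z(X)>z_1$ and $|y(X)-y(p)|<d$.*

Indeed, the supersolution $(y-y(p))^2-2z$ attains its minimum over $\Delta(\omega)$ at a boundary point $X$. There $(y(X)-y(p))^2\le2(z(X)-z(p))$. So $z(X)>z_1$, which forces $X\in\omega$, and (P) follows.

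**(Q)** *If $|y|\le(\Lambda-1)d$ on $\omega$, then $\Delta(\omega)$ misses the side faces $\{|y|=\Lambda d\}$ of $\mathcal B$.*

Indeed, a point of $\Delta(\omega)$ on a side face is an interior point of $\Delta(\omega)$. After moving it slightly upward in that face if $z=z_1$, it contradicts (P).

For a regular value $c$ of $y|_\Sigma$ with $|c|\le(\Lambda-1)d$, let $C_c=\Sigma\cap\mathcal B\cap\{y=c\}$. This is a compact $1$-manifold with one endpoint on each top arc and each bottom arc.

*Step 1: $C_c$ contains no closed curve.* Suppose $\omega$ is one. If $\Delta(\omega)$ were a disc, $Ly=0$ would give $y\equiv c$ on it, contradicting regularity. So $\Delta(\omega)$ reaches $\Sigma_0$, and hence meets $\partial\mathcal B$. It misses the top face by (3.2) and the side faces by (Q). If it met a bottom arc, it would contain the whole arc, since that arc is disjoint from $\partial\Delta(\omega)$. This also contradicts (Q).

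*Step 2: if arcs of $C_c$ and $C_{\tilde c}$ join the same two bottom arcs, with $c<\tilde c$, then $\tilde c-c<2d$.* These two arcs and the two bottom subarcs between them form a Jordan curve $\omega$. By (Q), the continuations of the bottom subarcs to $y>\tilde c$ lie outside $\Delta(\omega)$. Near a corner at $y=\tilde c$, the region $\Delta(\omega)$ is therefore the quadrant $\{y\le\tilde c,\ z\ge z_1\}$.

It follows that $\Delta(\omega)$ lies on the upper side of the whole adjacent bottom subarc. So it contains a point with $y=(c+\tilde c)/2$ and $z>z_1$. Now apply (P).

*Step 3: separation of the sheets.* By Step 2, the values $c$ for which $C_c$ has an arc with both endpoints on the bottom lie in a set of measure at most $n^2d$. Choose regular values $c_\pm$ outside this set with
$$(\Lambda-n^2-2)d\le\pm c_\pm\le(\Lambda-1)d.$$
Each $C_{c_\pm}$ consists of $n$ disjoint arcs running from bottom to top in a planar rectangle. They preserve the order in $x$.

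Let $\mathcal B'=\mathcal B\cap\{c_-\le y\le c_+\}$. Then $\Sigma\cap\partial\mathcal B'$ consists of $n$ disjoint Jordan curves $\omega_1,\dots,\omega_n$. Each contains one top arc and projects with degree $\pm1$ to the boundary of the rectangle $\Pi(\mathcal B')$.

Every $\omega_i$ reaches height $z_2$. By (3.2), the interior of $\Delta(\omega_j)$ therefore misses all of them. Near the top arc of $\omega_j$, this interior lies in $\mathcal B'$. Hence $\Delta(\omega_j)\subset\mathcal B'$, and it is a disc. These $n$ discs are exactly the components of $\Sigma\cap\mathcal B'$, and each projects onto $\Pi(\mathcal B')$.

If $\Lambda$ is large, the discs define $n$ separate rescaled flows without boundary near the given compact set. Each has limit measure at least that of the plane, and the total is $n$ times the plane. So each converges with multiplicity one, and hence smoothly by (F2). ∎

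## 4. Proof of Theorem B

### The cylindrical case

Here every blow-down vanishes for $t\ge0$. Let $X_k\to\infty$ in $\Sigma$ and set $r_k=|X_k'|+|z(X_k)|^{1/2}$. Then $(X_k'/r_k,0)\in M^k_{t_k}$ for $t_k=-z(X_k)/r_k^2$. By (F2), every limit $(\xi,t)$ of $(X_k'/r_k,t_k)$ satisfies $|\xi|^2=-2t$. Since also $|\xi|+|t|^{1/2}=1$, we get $|X'|^2/z\to2$ at infinity.

Enlarge $\Sigma_0$ so that the annular ends miss the $z$-axis. Lemma 3.1 gives arbitrarily high slices containing $m$ embedded circles, each winding once around that axis. Each circle is essential in its annular end. By (3.2), no two lie in the same end. Together with Lemma 3.3, this shows that there are exactly $m$ ends, and alternative 2 holds.

### The planar case

If $m=1$, then $\Sigma$ is a plane. Assume $m\ge2$.

Fix $\theta\in(0,\frac1{10})$ and let $r$ be large. By Proposition 3.4, after a rotation about the $z$-axis depending on $r$, the set
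$$\Sigma\cap\{|x|,|y|\le2r,\ \theta^2r^2/4\le z\le2r^2\}$$
consists of graphs $x=u_j(y,z)$ with $u_1<\dots<u_m$. As $r\to\infty$, the functions
$$U_j(y,z,t)=r^{-1}u_j(ry,\,rz-r^2t)$$
tend smoothly to $0$ on $\{|y|,|z|\le2,\ -1\le t\le-\theta^2/3\}$. They solve
$$U_t=a^{il}(DU)U_{il},\qquad a^{il}(p)=\delta_{il}-\frac{p_ip_l}{1+|p|^2}.$$

For large $s$, let $g(s)$ be the distance between the two outermost of the $m$ arcs of $\Sigma\cap\{z=s,\ |X'|\le\sqrt s\}$. This does not depend on the rotation.

**Lemma 4.1.** *For every $\alpha>0$, $g(r^2)=O(r^\alpha)$. Moreover, for large $r$,*
$$\max_{|y|\le r}(u_m-u_1)(y,\theta^2r^2)\le C(\theta)\,g(\theta^2r^2/2). \tag{4.1}$$

*Proof.* Put $v=u_m-u_1$. Since the slopes are small, for $\theta^2r^2/2\le s\le r^2$ we have
$$\tfrac12\min_{|y|\le r}v(y,s)\le g(s)\le v(0,s).$$
The positive function $U_m-U_1$ solves a linear equation whose coefficients tend smoothly to those of the heat equation. The parabolic Harnack inequality between the times $-\theta^2$ and $-\theta^2/2$ gives (4.1).

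Between the times $-1/4$ and $-\theta^2$ it gives $g(r^2/4)\le C_0\,g(\theta^2r^2)$ for $r\ge r(\theta)$, with $C_0$ independent of $\theta$. Choose $\theta$ so that $C_0\le(2\theta)^{-\alpha}$, and iterate. ∎

Next we show that this gap controls the whole surface. Let $P_r=\{|X'|\le r,\ |z|\le r^2\}$.

**Lemma 4.2.** *Suppose $g(r^2)=O(r^\alpha)$ for some $0\le\alpha<1$. Then, after one fixed rotation about the $z$-axis, $|x|\le Cr^\alpha$ on $\Sigma\cap P_r$ for all $r\ge1$.*

*Proof.* For large $r$ define
$$W(r)=\min_{e,\,c}\ \max_{\Sigma\cap P_r}|e\cdot X-c|\le r,$$
where $e$ ranges over horizontal unit vectors and $c\in\mathbb R$. Use the $r$-dependent coordinates above and write $W=W(r)$. Up to (4.2), constants $C$ are independent of $\theta$.

There is an affine function $\ell(y)$ with $|x-\ell(y)|\le10W$ on $\Sigma\cap P_r$. If $W\ge r/10$, take $\ell=0$. Otherwise, testing at points of a sheet with $y=\pm r/2$ shows that the optimal $e$ has $|e\cdot e_2|\le1/4$, and we divide by $e\cdot e_1$.

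The function $U_1-r^{-1}\ell(ry)$ solves the linear equation $f_t=a^{il}(DU_1)f_{il}$. It is bounded by $10W/r$ on $\{|y|\le\frac34,\ |z|\le1,\ -\frac12\le t\le-\theta^2\}$. Put $s=\theta^2r^2$. Interior estimates give
$$|\partial_y(u_1-\ell)|\le CW/r,\qquad|\partial_y^2u_1|\le CW/r^2\qquad\text{for }z=s,\ |y|\le r/2.$$
Let $\ell_1$ be the tangent line of $u_1(\cdot,s)$ at $y=0$, and put $f=x-\ell_1(y)$. Then $Lf=0$, and $|f|\le CW$ on $\Sigma\cap P_r$.

Set $b=|X'|^2+4(s-z)$, so that $Lb\le0$. The compact set $Q=\Sigma\cap\{z\le s,\ b\le r^2/4\}$ satisfies $\Sigma\cap P_{\theta r}\subset Q\subset P_r$. On its boundary,
$$|f|\le CWb/r^2+C(\theta)r^\alpha.$$
Where $b=r^2/4$, this follows from $|f|\le CW$. Where $z=s$, it follows from Taylor's theorem and (4.1). By the maximum principle it holds throughout $Q$. Since $b\le9\theta^2r^2$ on $P_{\theta r}$ and $|Df|\ge1$, we obtain
$$W(\theta r)\le C\theta^2W(r)+C(\theta)r^\alpha\qquad(r\ge r(\theta)). \tag{4.2}$$

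Fix $\theta$ with $C\theta\le\frac12$. Then $\varepsilon(r)=W(r)/r\le1$ satisfies
$$\varepsilon(r)\le\tfrac12\varepsilon(r/\theta)+C'r^{\alpha-1}.$$
Iterating towards infinity yields $W(r)=O(r^\alpha)$.

The set $\Sigma\cap P_r$ contains two points at horizontal distance at least $r$. Hence the optimal directions at scales $r$ and $2r$ differ, up to sign, by $O(r^{\alpha-1})$. Along dyadic scales they therefore converge at this rate to a direction, which we rotate to $e_1$. Comparing with a fixed point of $\Sigma$ gives the claim. ∎

Apply Lemmas 4.1 and 4.2 with $\alpha=1/10$. In fixed coordinates we obtain
$$|x|\le C(1+|y|+|z|)^{1/10}\quad\text{on }\Sigma. \tag{4.3}$$
This allows us to extend the sheets beyond the parabolic region.

**Lemma 4.3.** *For large $z_*$, the part of $\Sigma$ over $\Omega=\{z\ge z_*,\ |y|\le z^{3/4}\}$ consists of $m$ graphs $x=u_j(y,z)$. Moreover $|Du_j|+\sqrt z\,|D^2u_j|\to0$ as $z\to\infty$ in $\Omega$.*

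*Proof.* Call a point $q=(y,z)$ with $|y|\le z$ *full* if $\Sigma$ has at least $m$ points over each point of the disc of radius $z^{1/5}$ about $q$. By (4.3), every blow-down is supported in $\{x=0\}$. So Proposition 3.4 shows that $(0,z)$ is full for all large $z$.

We claim that if $(y,z)$ is full and $z$ is sufficiently large, then $(\tilde y,z+z^{2/5})$ is full whenever $|\tilde y-y|\le z^{1/5}$.

To see this, take any sequence of full points $p_k=(0,y_k,z_k)$ with $z_k\to\infty$, and put $r_k=z_k^{1/5}$. By (4.3), any limit flow is supported in $\{x=0\}$. On the unit disc, $\mu_0$ is at least $m$ times area. By (F2) and $\lambda=m$, the measure $\mu_t$ is exactly $m$ times the plane for all $t<0$. Proposition 3.4 at $t=-1$ proves the claim.

Given a large $z$, define $z^{(0)}=z$ and $z^{(i+1)}+(z^{(i+1)})^{2/5}=z^{(i)}$. These heights are at least $z/2$ for $i\le N=\lfloor z^{3/5}/2\rfloor$. Start from $(0,z^{(N)})$ and apply the claim $N$ times. Since $N(z/2)^{1/5}\ge z^{4/5}/3$, every $(y,z)$ with $|y|\le z^{4/5}/3$ is full.

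Finally, take $p_k=(0,y_k,z_k)$ with $|y_k|\le z_k^{3/4}$ and $z_k\to\infty$, and put $r_k=\sqrt{z_k}$. For $|t|<1/2$, any limit $\mu_t$ is supported in $\{x=0\}$ and is at least $m$ times that plane. The entropy bound forces equality. Proposition 3.4 and (4.3) finish the proof. ∎

We can now bound the gap. Each $u=u_j$ solves $a^{il}(Du)u_{il}+u_z=0$ on $\Omega$. Therefore $u_z\to0$ at infinity. Differentiating in $z$ gives $\mathcal Lu_z=0$, where
$$\mathcal L=a^{il}(Du)\partial_{il}+b^i\partial_i+\partial_z,\qquad|b|\le C|D^2u|=o(z^{-1/2}).$$

Fix $K_0>0$ with $56\xi^6\le\xi^8+K_0$ for all $\xi$, and put $\psi=y^8z^{-6}+K_0z^{-2}$. Writing $\xi=y/\sqrt z$, we compute
$$z^3\mathcal L\psi\le56\xi^6-6\xi^8-2K_0+o(1)(\xi^8+K_0).$$
This is negative on $\Omega$ after increasing $z_*$.

On $\partial\Omega$, the function $\psi$ is bounded below by a positive constant and $u_z$ is bounded. The maximum principle therefore gives $|u_z|\le C\psi$ on $\Omega$. In particular $|u_z(0,z)|\le Cz^{-2}$.

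So every $u_j(0,z)$ is bounded, and hence $g$ is bounded. Lemma 4.2 with $\alpha=0$ shows that $\Sigma$ lies in a vertical slab. This proves Theorem B. ∎

## 5. Translators of arbitrary genus in a slab

In this section $\Sigma$ lies in a slab and $\lambda<3$. There is no assumption on the genus. We prove that $\Sigma$ is mean convex.

The slab is vertical, since otherwise the blow-downs would vanish for $t<0$. By (F2), $\lambda$ is then an integer. If $\lambda=1$, then $\Sigma$ is a plane. So assume $\lambda=2$, and normalize
$$\sup_\Sigma x=w=-\inf_\Sigma x,\qquad w>0.$$
Let $S=\Pi(\Sigma)$, which is closed, and put $\tau=|\nabla x|^2=\nu_2^2+\nu_3^2$. From now on $B_r(q)$ denotes a disc in the $(y,z)$-plane. Functions of $(y,z)$ are also regarded as functions on $\Sigma$.

The surface $\Sigma$ separates $\mathbb R^3$ into two components. The half-spaces $\{x>w\}$ and $\{x<-w\}$ lie in the same one. Otherwise (F5), applied to a blow-down at a negative time where $\int H^2$ is locally bounded along a subsequence, would give odd multiplicity. Let $K$ be the other component. It lies in the slab.

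It follows that almost every point of $S$ has at least two preimages in $\Sigma$. Define the signed measure
$$\sigma=\Pi_\#(\text{area on }\Sigma)-2\,dy\,dz.$$
The area formula and the inequality $1-|\nu_1|\ge\tau/2$ give
$$\int\psi\,d\sigma\ge\frac12\int_\Sigma\psi\tau-2\int_{S^c}\psi\qquad(\psi\ge0). \tag{5.1}$$
By (F1), the $|\sigma|$-measure of unit squares is uniformly bounded.

### 5.1 The holes in the projection

Put $R=9w$ and $\mathcal C=\{(y,z):z\ge4w|y|\}$.

**Lemma 5.1.** *If $p\in S$, then $\operatorname{dist}(q,S)<R$ for every $q\in p+\mathcal C$.*

*Proof.* Suppose $\operatorname{dist}(q,S)\ge9w$. On the flow $\Sigma+te_3$, $t\ge0$, consider
$$F=x^2-4w\rho+t,\qquad\rho=|\Pi(X)-q|.$$
Initially $F\le-35w^2$, and $F\to-\infty$ at spatial infinity, locally uniformly in $t$.

Suppose $F$ reaches $-34w^2$ for a first time. At that maximum point $\rho>8w$ and $\nu$ is parallel to $DF$. Hence $\tau=16w^2/(16w^2+4x^2)\ge4/5$. Along the normal flow this gives
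$$0\le(\partial_t-\Delta)F\le1-2\tau+\frac{4w}\rho<0,$$
which is impossible.

So $F<-34w^2$ for all $t\ge0$. Thus $|p+te_3-q|>8w+t/(4w)$ for all $p\in S$ and $t\ge0$. Taking $t$ to be the height of $q-p$ excludes $q\in p+\mathcal C$. ∎

The next estimate takes the place of a genus bound.

**Lemma 5.2.** *For every $\eta>0$ there is $C_\eta$ such that, whenever $\rho=\operatorname{dist}(q,S)\in(0,R)$,*
$$\rho^2\le\int_{\Sigma\cap\Pi^{-1}B_{2\rho}(q)}(\eta\tau+C_\eta\nu_3^2).$$

*Proof.* Otherwise there are $q_k,\rho_k$ for which the integrals over these cylinders satisfy $\rho_k^{-2}\int\tau\le1/\eta$ and $\rho_k^{-2}\int\nu_3^2\to0$. Choose $X_k\in\Sigma$ with $|\Pi(X_k)-q_k|=\rho_k$.

The surfaces $\rho_k^{-1}\big(\Sigma-(x(X_k),q_k)\big)$ have bounded mean curvature and bounded area ratios. A subsequence converges to an integral varifold $V$. Its support misses $\mathbb R\times B_1$ and contains a point $(0,Y_0)$ with $|Y_0|=1$.

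In $Z=\mathbb R\times B_2$, the varifold $V$ is stationary, $\nu_3=0$ almost everywhere, and $\int_Z\tau\,dV\le1/\eta$. Testing with vector fields $\phi e_3$ shows that its weight measure is independent of $z$ in $Z$. It therefore vanishes in $Z\cap\{|y|<1\}$. Consequently $Y_0=(\pm1,0)$, say $(1,0)$.

By (F6), the support contains the strip $Z\cap\{y=1\}$. This strip has infinite area, and $\tau=1$ almost everywhere on it. This contradicts $\int_Z\tau\,dV\le1/\eta$. ∎

For $\psi\ge0$ put $\psi^*(q)=\sup_{B_{12R}(q)}\psi$. Let $p\in S$. Apply the Vitali covering lemma to the discs $B_{2\rho}(q)$ with $q\in(p+\mathcal C)\setminus S$ and $\rho=\operatorname{dist}(q,S)$. After renaming $\eta$, Lemmas 5.1 and 5.2 give
$$\int_{S^c}\psi\le\int_\Sigma\psi^*\,(\eta\tau+C_\eta\nu_3^2)\qquad\text{if $\psi\ge0$ vanishes outside }p+\mathcal C. \tag{5.2}$$

### 5.2 Uniform convergence to two planes

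**Proposition 5.3.** *There are $C,c,s_0>0$ such that for all $p\in S$ and $s\ge s_0$,*
$$\int_{\Sigma\cap\Pi^{-1}B_{\sqrt s}(p+se_3)}\tau\le Ce^{-c\sqrt s}.$$

*Proof.* Translate so that $p=0$. All constants below are independent of $p$. Let $h\ge24R+2$ and put
$$\varrho=\sqrt{y^2+h^2},\qquad\Phi=\begin{cases}e^{-\varrho^2/(16z)},&z>0,\\0,&z\le0.\end{cases}$$
The function $\Phi$ is smooth. For $z>0$,
$$\Phi_z=\frac{\varrho^2}{16z^2}\Phi,\qquad\frac{\Phi_y^2}\Phi\le\frac14\Phi_z.$$

Let $\chi=\chi_0(z/T)$, where $\chi_0$ is smooth and nonincreasing, equals $1$ on $(-\infty,1]$, and vanishes on $[2,\infty)$. Put $\phi=\chi\Phi$ and $\beta=-\chi_z\Phi\ge0$. We will let $T\to\infty$ with $h$ fixed.

The first variation formula for $\phi e_3$, together with $\int\phi_z\,dy\,dz=0$, gives
$$\int\phi_z\,d\sigma+\int_\Sigma\phi\nu_3^2=\int_\Sigma(\phi_z\nu_3^2+\phi_y\nu_2\nu_3).$$
We have $\phi_z=\chi\Phi_z-\beta$ and $|\phi_y\nu_2\nu_3|\le\frac12\phi\nu_3^2+\frac18\chi\Phi_z\tau$. Using (5.1), we obtain
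$$\frac38\int_\Sigma\chi\Phi_z\tau+\frac12\int_\Sigma\chi\Phi\nu_3^2\le2\int_{S^c}\chi\Phi_z+\int_\Sigma\chi\Phi_z\nu_3^2+\int\beta\,d\sigma. \tag{5.3}$$

*The cutoff term.* Let $k(s)=(\pi T)^{-1/2}e^{-s^2/T}$. Since $\lambda=2$ and $|x|\le w$, every translate of $k(y)k(z)$ has $\sigma$-integral at most $2e^{w^2/T}-2=O(T^{-1})$.

Let $\bar\beta$ be the convolution of $\beta$ with $k$ in the variable $z$. For $z\ge T$, the function $y\mapsto e^{-y^2/(16z)}$ is the convolution of $k$ with a positive Gaussian. Hence $\bar\beta$ is a nonnegative superposition of translates of $k(y)k(z)$, of total weight $\int\beta\,dy\,dz=O(T^{1/2})$. Thus $\int\bar\beta\,d\sigma\le CT^{-1/2}$.

Also, $\beta$ is supported in $\{T\le z\le2T\}$ and $|\beta_{zz}|\le CT^{-3}e^{-y^2/(64T)}$. So every translate of $|\beta_{zz}|$ has $|\sigma|$-integral $O(T^{-3/2})$. Since $k$ is even with variance $T/2$, Taylor's formula gives $\int|\bar\beta-\beta|\,d|\sigma|=O(T^{-1/2})$. Therefore
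$$\int\beta\,d\sigma\le CT^{-1/2}.$$

*The other two terms.* Let $G=\{\varrho\le\delta z\}$, where $0<\delta\le\min(1,\frac1{4w})$ is chosen below. Then $G\subset\mathcal C$.

Outside $G$, for $z>0$, the quantity $u=\varrho^2/(16z)$ exceeds $\delta\varrho/16$. Hence
$$\Phi_z=16\varrho^{-2}u^2e^{-u}\le Ce^{-\delta\varrho/32}.$$
Since $0<z<\varrho/\delta$ there, this region contributes at most $C_\delta e^{-c_\delta h}$ to the first two terms on the right of (5.3).

The $12R$-neighbourhood of $G$ lies in the convex set $G'=\{\varrho\le3\delta z\}$. On $G'$ we have $\Phi_z\le\delta^2\Phi$, and $|D\log\Phi_z|$ is bounded by an absolute constant. So $\psi=\chi\Phi_z1_G$ satisfies
$$\psi^*\le C_1\big(\chi+CT^{-1}1_{\{z\le3T\}}\big)\Phi_z1_{G'},$$
where $C_1$ depends only on $R$. The integral of $\Phi_z1_{G'}$ over $\Sigma\cap\{z\le3T\}$ is $O(T^{1/2})$. By (5.2), the contribution of $G$ to the two terms is therefore at most
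$$2C_1\eta\int_\Sigma\chi\Phi_z\tau+(2C_1C_\eta+1)\delta^2\int_\Sigma\chi\Phi\nu_3^2+O(T^{-1/2}).$$

Choose $\eta=1/(16C_1)$, and then $\delta$ with $(2C_1C_\eta+1)\delta^2\le\frac12$. Both integrals are absorbed into the left side of (5.3). Letting $T\to\infty$ gives
$$\int_\Sigma\Phi_z\tau\le Ce^{-ch}.$$
On $B_h(h^2e_3)$ we have $\Phi_z\ge ch^{-2}$. Take $h=\sqrt s$ and decrease $c$. ∎

Let $V_\infty=\{x=-w\}\cup\{x=w\}$. All translates of $\Sigma$ have $|H|\le1$, so their varifold convergence implies local Hausdorff convergence of supports.

**Proposition 5.4.** *As $s\to\infty$, $\Sigma-p-se_3\to V_\infty$ as varifolds, uniformly in $p\in S$.*

*Proof.* Let $V$ be a limit of $\Sigma-p_k-s_ke_3$, where $p_k\in S$ and $s_k\to\infty$. By Proposition 5.3, $V$ is stationary and has normal $\pm e_1$ almost everywhere. So it is a sum of planes $\{x=\text{const}\}$.

The total multiplicity is at most $2$ by the entropy bound. It is at least $2$ by (5.1), since (5.2) and Proposition 5.3 show that the area of the holes tends locally to zero. Thus $V=\{x=a_1\}+\{x=a_2\}$ for some $a_1\le a_2$.

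Fix $\zeta\in C_c^\infty(B_1)$ with integral $1$. For $j=1,2$ put
$$m_j(p,s)=\int_\Sigma x^j\,\zeta(\Pi(X)-p-se_3).$$
The first variation formula for the corresponding field $x^j\zeta e_3$ gives
$$|\partial_sm_j|\le C\int_{\Sigma\cap\Pi^{-1}B_1(p+se_3)}|\nu_3|\le Ce^{-c\sqrt s/2}.$$
So $m_j(p,s)$ converges as $s\to\infty$, uniformly in $p$.

The two moments $a_1+a_2$ and $a_1^2+a_2^2$ determine the pair of planes. Hence $\Sigma-p-se_3$ has a limit for each $p$. This limit is invariant under translations in $y$ and $z$, so it is independent of $p$. The uniform convergence of the moments then shows that the varifold convergence is uniform.

It remains to identify $a_1$ and $a_2$. Assume $0\in S$. If $|y|\le T/(8w)$, then $(y,T/2)\in\mathcal C$ lies within distance $R$ of $S$. Uniform convergence therefore gives
$$x\le a_2+o(1)\quad\text{on }\Sigma\cap\{z=T,\ |y|\le T/(8w)\}\quad\text{as }T\to\infty.$$
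Put $b=y^2+2(T-z)$, so that $Lb\le0$. On the compact set $\Sigma\cap\{z\le T,\ b\le(T/8w)^2\}$, the maximum principle gives
$$x\le a_2+o(1)+2w(8w/T)^2\,b.$$
At any fixed point $b=O(T)$. Letting $T\to\infty$ shows that $x\le a_2$ on $\Sigma$. Hence $a_2=w$, and similarly $a_1=-w$. ∎

**Lemma 5.5.** *Let $V$ be a varifold limit of $\Sigma-p_k$ with $p_k\in S$. Then $V$ is a smooth properly embedded translator, and the convergence is smooth with multiplicity one. If $V\ne V_\infty$, then $V$ is connected and is not invariant under any translation by $ae_1+he_3$ with $h>0$.*

*Proof.* Uniformity in Proposition 5.4 gives
$$V-se_3\to V_\infty\quad\text{as }s\to\infty. \tag{5.4}$$

The Brakke flow $V+te_3$ has entropy at most $2$. Suppose $V$ has density at least $2$ at some point. Equality in Huisken's formula then makes this flow backward self-similar about that point. Since the flow stays in a slab, it lies in a single plane. This contradicts (5.4).

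So all densities of $V$ are less than $2$. The link of any tangent cone is a geodesic network in $\mathbb S^2$ with all densities less than $2$. The cone is a limit of rescalings of $\Sigma$, so (F5) excludes triple junctions. The link is therefore a single great circle of multiplicity one. Allard's theorem gives regularity and smooth convergence.

If $V$ is disconnected, (F1) shows that it consists of two vertical planes, and (5.4) gives $V=V_\infty$. If $V$ is invariant under translation by $ae_1+he_3$ with $h>0$, then $a=0$ because $V$ lies in the slab. Again (5.4) gives $V=V_\infty$. ∎

### 5.3 Sliding

For $h>0$, call $X\in\Sigma$ *$h$-bad* if $X+he_3\notin\overline K$. We show that there are no bad points.

Let $\mathcal G$ be the set of points $q$ such that, over $B_1(q)$, the surface consists of exactly two graphs $x=u_\pm$ with $|u_\pm\mp w|<w/2$ and $|Du_\pm|<1$. Over such a disc, $\overline K=\{u_-\le x\le u_+\}$.

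**Lemma 5.6.** *If an $h$-bad point exists, then there is an $h$-bad point $X$ for which $\Pi(X)$ and $\Pi(X)+he_3$ are not both in $\mathcal G$.*

*Proof.* Suppose not. By symmetry we may assume that some $h$-bad point has $x>0$. At every such point,
$$u_+(\Pi(X))-u_+(\Pi(X)+he_3)>0.$$
Let $a>0$ be the supremum of these differences, and let $X_k$ be a maximizing sequence. Pass to a limit $V$ of $\Sigma-\Pi(X_k)$.

The upper graphs converge to graphs of a function $u$ over $B_1(0)$ and $B_1(he_3)$. We have $u(Y)-u(Y+he_3)\le a$ on $B_1(0)$, since a positive difference before the limit always comes from an $h$-bad point. Equality holds at $Y=0$.

As $a>0$, we have $V\ne V_\infty$, so $V$ is connected. The translators $V+he_3$ and $V+ae_1$ touch, with one locally on one side of the other. They coincide by (F6), contradicting Lemma 5.5. ∎

Suppose bad points exist. Let $h_*\in(0,\infty]$ be the supremum of the values $h$ that admit one. By Lemma 5.6, there are $h_k\to h_*$ and $h_k$-bad points $X_k$ such that, with $p_k=\Pi(X_k)$,
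$$p_k\text{ and }p_k+h_ke_3\text{ are not both in }\mathcal G. \tag{5.5}$$
Pass to a subsequence so that $\Sigma-p_k\to V$ and $X_k-p_k\to X\in V$.

*Case $h_*=\infty$.* By Proposition 5.4 and Allard's theorem, $\Sigma-p_k-h_ke_3\to V_\infty$ smoothly. Since $X_k$ is $h_k$-bad, $|x(X_k)|\to w$. Thus $V$ touches a boundary plane of the slab, and so contains it. Lemma 5.5 then forces $V=V_\infty$. Both points in (5.5) lie in $\mathcal G$ for large $k$, a contradiction.

*Case $h_*<\infty$.* The set of $h$ that admit a bad point is open, so $\Sigma+h_*e_3\subset\overline K$. The segment from $X_k+h_ke_3$ to $X_k+h_*e_3$ therefore meets $\Sigma$. Hence $X+h_*e_3\in V$.

By smooth convergence with multiplicity one, $V+h_*e_3$ lies locally on one side of $V$ at this point. If $V\ne V_\infty$, then $V$ is connected, and (F6) gives $V+h_*e_3=V$, contrary to Lemma 5.5. So $V=V_\infty$. Since $h_k$ is bounded, this again contradicts (5.5).

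We conclude that $\Sigma+he_3\subset\overline K$ for all $h>0$. Letting $h\to0$ gives $\nu_3\ge0$ for the normal pointing into $K$. Hence $\Sigma$ is mean convex.

## 6. Proofs of Theorem A and Corollary C

*Proof of Theorem A.* If $\Sigma$ lies in a slab, it is mean convex by Section 5, and the classification of [SX, HIMW] applies.

Otherwise $\Sigma$ has finite genus, and Theorem B gives $\lambda=m\sqrt{2\pi/e}$. Since $2\sqrt{2\pi/e}>3$, we have $m=1$. By [He], $\Sigma$ is the bowl. ∎

*Proof of Corollary C.* For part 1, a surface with one end satisfying alternative 2 of Theorem B has $m=1$. It is the bowl by [He].

For part 2, part 1 shows that $\Sigma$ lies in a slab. The main theorem of [GMM1] states that a complete embedded simply connected translator in a slab, with entropy $3$ and containing a vertical line, is a pitchfork.

For part 3, we use two facts from [GMM1, Section 3]. A complete connected translating graph in any direction is simply connected. If it lies in a slab transverse to the direction of the graph, then it is a plane. By part 1, any such graph other than a plane or the bowl therefore lies in a slab parallel to its direction. Its domain then lies in a strip. ∎
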